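\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{Def}[subsubsection]{Definition}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\cB}{{\mathcal B}}\nc{\cF}{{\mathcal F}}\nc{\cG}{{\mathcal G}}\nc{\cI}{{\mathcal I}}
\nc{\cL}{{\mathcal L}}\nc{\cN}{{\mathcal N}}\nc{\cT}{{\mathcal T}}\nc{\cU}{{\mathcal U}}
\nc{\cV}{{\mathcal V}}\nc{\cX}{{\mathcal X}}\nc{\cZ}{{\mathcal Z}}
\nc{\A}{{\mathbb A}}\nc{\OO}{{\mathbb O}}\nc{\PP}{{\mathbb P}}\nc{\LL}{{\mathbb L}}
\nc{\CC}{{\mathbb C}}\nc{\Gm}{{\mathbb G}_m}
\renewcommand{\gg}{\mathfrak g}
\nc{\gp}{\mathfrak p}\nc{\gq}{\mathfrak q}\nc{\gu}{\mathfrak u}\nc{\gl}{\mathfrak l}\nc{\gn}{\mathfrak n}
\nc{\Bun}{\on{Bun}}\nc{\Bunt}{\widetilde{\on{Bun}}}\nc{\Nilp}{\on{Nilp}}\nc{\SiSu}{\on{SS}}
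\nc{\RG}{\on{R\Gamma}}\nc{\Eis}{\on{Eis}}\nc{\CT}{\on{CT}}\nc{\GL}{\on{GL}}\nc{\Lie}{\on{Lie}}
\nc{\IndCoh}{\on{IndCoh}}\nc{\QCoh}{\on{QCoh}}\nc{\LS}{\on{LS}}\nc{\Ad}{\on{Ad}}
\nc{\rH}{\on{H}}\nc{\ev}{\mathit{ev}}\nc{\iso}{\,\widetilde\to\,}\nc{\ov}{\overline}
\nc{\QED}{\hfill$\square$}

\begin{document}
\title{Fourier coefficients and singular support on $\Bun_G$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that Lysenko's filtration of $Shv_{\Nilp}(\Bun_G)$ by the vanishing of Fourier coefficients is the filtration by singular support. This holds for all nilpotent orbits and for $\ell$-adic sheaves in zero or very good characteristic. We show that this filtration is compatible with Eisenstein series, and that in characteristic zero it jumps only at special orbits. For $\GL_n$ we compute it on the spectral side, which proves a corrected form of Lysenko's main conjecture for this group.
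\end{abstract}
\maketitle

\section{Introduction}

\sssec{} For a representation of a $p$-adic group, the largest nilpotent orbits supporting a generalized Whittaker model are the largest orbits in the wave front set of its character \cite{MW}. Lysenko \cite{Ly} introduced the corresponding Fourier coefficients for sheaves on $\Bun_G$. His main theorem (\cite{Ly}, Theorem~2.1.11) says that their vanishing is preserved by Hecke functors, so that they define a Hecke stable filtration. He conjectured that on $Shv_{\Nilp}(\Bun_G)$ this is the filtration by singular support. He also made conjectures on special orbits, on Eisenstein series and on the spectral side.

\sssec{} The earlier results known to us concern the two ends of the filtration, in characteristic zero. F{\ae}rgeman and Raskin \cite{FR} treated the regular orbit for $\mathcal D$-modules. Nadler and Taylor \cite{NT} identified the first Whittaker coefficient with a microstalk, and Bogdanova \cite{Bo} extended this to twisted sheaves and other conductors. F{\ae}rgeman \cite{Fa} treated the step given by the zero orbit. An analog for categorical representations of the finite-dimensional group $G$, covering all orbits, is due to Dhillon and F{\ae}rgeman \cite{DF}.

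\sssec{} We determine the whole filtration of $Shv_{\Nilp}(\Bun_G)$, for any $G$ and also in positive characteristic (Theorem~\ref{Th_main}). We then apply this to the three other conjectures. These applications have the following limits. The conjectures on special orbits and on Eisenstein series are stated in \cite{Ly} for all sheaves. We prove them for sheaves with nilpotent singular support, the first one in characteristic zero. The spectral side is treated only for $\GL_n$.

\sssec{} The use of a hyperbolic $\Gm$-action to localize a coefficient at one covector comes from \cite{NT}. Our extremal covectors generalize the choice of a minimal conductor in \cite{Bo}. We replace the real analytic Morse theory of these papers by Braden's theorem and by auxiliary linear variables, as in dimensional reduction \cite{Da}. This is what allows positive characteristic and odd orbits. The use of Losev's inequality in Section~\ref{Sect_special} follows \cite{FR, DF}.

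\ssec{Conventions}

\sssec{} Let $k$ be algebraically closed of characteristic $p\ge 0$. Let $X$ be a smooth projective connected curve with canonical bundle $\Omega$, and $G$ a connected reductive group. As in \cite{Ly}, $p$ is zero or very good, and we fix an invariant isomorphism $\gg\iso\gg^*$. We use ind-constructible sheaves with coefficients in $e=\ov{\mathbb Q}_\ell$, as in \cite{AGKRRV}. Points are $k$-points, and unmarked restrictions are $*$-restrictions.

A point of $T^*\Bun_G$ is a Higgs bundle $(E,\varphi)$. It has \emph{type} $\OO$ if $\varphi$ generically takes values in the nilpotent orbit $\OO$. Write $\cN\subset\gg$ for the nilpotent cone.

\sssec{}\label{Sect_ind}
Let $K\in Shv(\Bun_G)$. A \emph{piece} of $K$ is a constructible perverse subsheaf of some ${}^p\rH^i(K)|_{\cU}$, where $\cU\subset \Bun_G$ is open and quasi-compact. Let $\SiSu(K)$ be the union of the singular supports of the pieces. For a closed $G$-invariant cone $Y\subset\gg$, the category $Shv_Y(\Bun_G)$ consists of those $K$ for which all Higgs fields in $\SiSu(K)$ take values in $Y$. For $Y=\cN$ this is $Shv_{\Nilp}(\Bun_G)$.

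Each ${}^p\rH^i(K)|_{\cU}$ is a filtered union of pieces. So, if a continuous functor of finite cohomological amplitude on $Shv(\cU)$ kills the pieces, it kills $K$. The same applies to bounds on the singular support of its values.

\sssec{} For a function $g$ write $\Phi_g$ for the vanishing cycles, normalized so that $\Phi_g[-1]$ is t-exact. Let $F$ be constructible on a smooth scheme $A$, and $a\in A$. We use the following facts; for $\ell$-adic coefficients see \cite{Ba} and (\cite{UYZ}, Section~5).
\begin{itemize}
\item[(S1)] Let $f: A\to A'$ with $A'$ smooth. If no nonzero covector at $f(a)$ pulls back to a point of $\SiSu(F)$ over $a$, then $f$ is universally locally acyclic (ULA) for $F$ near $a$. Moreover, $\SiSu(F)$ is the closure of the set of differentials $du_z$, where $u$ is a function which is not locally acyclic for $F$ at $z$ (\cite{Be}, Section~1).
\item[(S2)] Assume $F$ perverse, $g(a)=0$, and $dg_z\notin\SiSu(F)$ for all $z\ne a$ near $a$. Then $\Phi_g(F)_a$ is placed in degree $-1$, and it is nonzero iff $dg_a\in\SiSu(F)$. Indeed, its total dimension is given by the Milnor formula, and the characteristic cycle of $F$ is effective with support $\SiSu(F)$ (\cite{Sa}, Theorem~5.9 and Proposition~5.14).
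\end{itemize}

\sssec{}\label{Sect_orbits}
A cocharacter $h$ of $G$ gives a grading $\gg=\oplus\,\gg_i$. Let $M, P, P^-, U, V, V'$ be the subgroups attached to the weights $0$, $\ge 0$, $\le 0$, $\ge 1$, $\ge 2$, $\ge 3$ respectively. A nilpotent orbit $\OO$ has a Jacobson--Morozov cocharacter $h_{\OO}$ (for $p>0$, an associated cocharacter) with the following properties (\cite{Ja}, Sections~5 and 8; \cite{Pr}).
\begin{itemize}
\item[(N1)] The group $M$ has an open orbit $\gg_{-2}^0$ on $\gg_{-2}$, one has $\OO\cap\gg_{\le -2}=\gg^0_{-2}+\gg_{\le -3}$, and $G\times^{P^-}(\OO\cap\gg_{\le -2})\to\OO$ is an isomorphism.
\item[(N2)] The weighted Dynkin diagram of $h_{\OO}$ is that of a nilpotent orbit in characteristic zero.
\end{itemize}
These properties and the self-duality of the Lie algebra also hold for Levi subgroups of $G$. So Theorem~\ref{Th_main} below applies to them as well.

\section{Main results}

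\ssec{Fourier coefficients}

\sssec{}\label{Sect_def}
We recall the definitions of (\cite{Ly}, Section~2.1). Take $h=h_{\OO}$. Consider pairs $(\cF,s)$, where $\cF$ is a $P/V'$-torsor on $X$ with induced $M$-torsor $E_M$, and $s\in\rH^0(X,(\gg_{-2})_{E_M}\otimes\Omega)$ lies generically in $\gg_{-2}^0$. Let $\cX_{\cF}$ classify liftings to $P$ of the $P/V$-torsor induced by $\cF$. Modulo $V'$, such a lifting differs from $\cF$ by a $(\gg_2)_{E_M}$-torsor. Pairing with $s$ gives $\ev_s:\cX_{\cF}\to\A^1$.

The Fourier coefficient of $K\in Shv(\Bun_G)$ is a complex on the stack of pairs $(\cF,s)$. Up to a shift its $*$-fibres are
$$
\RG_c(\cX_{\cF}, K|_{\cX_{\cF}}\otimes\ev_s^*\cL_{\psi}),
$$
where $\cL_\psi$ is the Artin--Schreier sheaf. Let $\cF_{\OO}\subset Shv(\Bun_G)$ consist of the objects for which this complex vanishes. Since $s$ can be rescaled, it is equivalent to ask that the $!$-direct image of $K$ under $\ev_s$, formed in families, be constant along $\A^1$. For $p=0$ this is the meaning of vanishing in the Kirillov model.

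For a closed $G$-invariant $Y\subset\cN$ set
$$
F_{\Nilp,Y}=Shv_{\Nilp}(\Bun_G)\cap\bigcap_{\OO\not\subset Y}\cF_{\OO}.
$$

\begin{Thm}\label{Th_main}
Let $K\in Shv(\Bun_G)$, and let $\OO$ be a nilpotent orbit.

\noindent
i) If $\SiSu(K)$ has no point of type $\OO$, then $K\in\cF_{\OO}$.

\noindent
ii) If $K\in Shv_{\Nilp}(\Bun_G)$ and $\OO$ is maximal among the types of points of $\SiSu(K)$, then $K\notin\cF_{\OO}$.

\noindent
Consequently, for every closed $G$-invariant $Y\subset\cN$,
$$
F_{\Nilp,Y}=Shv_Y(\Bun_G).
$$
\end{Thm}

The last equality is (\cite{Ly}, Conjecture~2.1.13). Part i) gives the inclusion $\supset$. If some type in $\SiSu(K)$ lies outside $Y$, then so does a maximal one, so ii) gives the inclusion $\subset$.

\sssec{} Theorem~\ref{Th_main} strengthens the Hecke stability of $F_{\Nilp,Y}$ proved in \cite{Ly}. That stability now reflects the fact that a Hecke modification does not change a Higgs field at the generic point of $X$. In addition, $F_{\Nilp,Y}$ is stable under perverse truncations, under perverse subquotients, and under Verdier duality of constructible objects.

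\begin{Thm}\label{Th_special}
Assume $p=0$, and let $K\in Shv_{\Nilp}(\Bun_G)$. Every orbit which is maximal among the types of points of $\SiSu(K)$ is special. Hence $F_{\Nilp,Y}=F_{\Nilp,Y^{sp}}$, where $Y^{sp}$ is the union of the closures of the special orbits contained in $Y$.
\end{Thm}

This gives (\cite{Ly}, Conjecture~2.1.18) on $Shv_{\Nilp}(\Bun_G)$, including for the exceptional groups. For automorphic forms see \cite{JLS}.

\ssec{Parabolic induction}

\sssec{} Let $Q\subset G$ be a parabolic subgroup with Levi subgroup $L$, and write $\gq=\gl\oplus\gn$. Let $\tilde\gp:\Bunt_Q\to\Bun_G$ and $\tilde\gq:\Bunt_Q\to\Bun_L$ be the projections from the Drinfeld compactification (\cite{BG}; \cite{Ly}, Section~2.3.4). The functors $\Eis_!$ and $\Eis_{!*}$ are given by
$$
K\mapsto\tilde\gp_!(\tilde\gq^*K\otimes\cI).
$$
For $\Eis_!$ the sheaf $\cI$ is the extension by zero of the constant sheaf on $\Bun_Q$. For $\Eis_{!*}$ it is the IC-sheaf.

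\begin{Thm}\label{Th_Eis}
Let $Y_L\subset\gl$ be a closed $L$-invariant cone, and $Y=\Ad(G)(Y_L+\gn)$. Both $\Eis_!$ and $\Eis_{!*}$ send $Shv_{Y_L}(\Bun_L)$ to $Shv_Y(\Bun_G)$. In particular, if $\OO'\subset\gg$ is induced from a nilpotent orbit $\OO\subset\gl$, both send $F_{\Nilp,\ov\OO}(L)$ to $F_{\Nilp,\ov{\OO'}}(G)$.
\end{Thm}

On $Shv_{\Nilp}$ this proves (\cite{Ly}, Conjecture~2.3.6) and answers the question of (\cite{Ly}, Section~2.3.8). That Eisenstein series preserve nilpotence of the singular support was known (\cite{GR}, Proposition~1.4.2; see also \cite{FH}).

\ssec{The spectral side}

\sssec{} Let $G=\GL_n$, with the assumptions on $p$ made in \cite{GR}. Write $\LS_{\check G}$ for the stack of local systems with restricted variation. Gaitsgory and Raskin (\cite{GR}, Theorem~1.3.9) established the equivalence
$$
\LL_G: Shv_{\Nilp}(\Bun_G)\iso\IndCoh_{\Nilp}(\LS_{\check G}).
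$$
The duality $d$ on nilpotent orbits is here the transposition of partitions. For a closed invariant $Y\subset\cN$ set $Y^{\vee}=\bigcup_{\OO\not\subset Y}d(\OO)$. This set is closed.

\begin{Thm}\label{Th_GL}
The functor $\LL_G$, followed by the right adjoint to the inclusion of $\IndCoh_{Y^\vee}(\LS_{\check G})$, induces an equivalence
$$
Shv_{\Nilp}(\Bun_G)/F_{\Nilp,Y}\iso\IndCoh_{Y^{\vee}}(\LS_{\check G})
$$
compatible with Hecke functors.
\end{Thm}

\begin{Cor}\label{Cor_GL}
The category $\IndCoh_{\ov{d(\OO)}}(\LS_{\check G})$ is obtained in this way for exactly one $Y$, namely the union of the orbits whose closure does not contain $\OO$.
\end{Cor}

The main conjecture of \cite{Ly}, Conjecture~2.2.2, uses instead the union of the orbits strictly smaller than $\OO$. So $\LL_G$ induces the equivalence predicted there iff $\OO$ is comparable with every orbit. This is always so for $n\le 5$. It fails for the partition $(3,3)$, which is not comparable with $(4,1,1)$.

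\section{Fourier coefficients as vanishing cycles}

In this section we prove Theorem~\ref{Th_main} i) and construct the functors used for ii). For the zero orbit $\cF_{\OO}=0$, and both claims are clear. So we consider only nonzero orbits.

\ssec{Actions of $\Gm$}

\sssec{} For $\cG\in Shv(\A^1)$ set $\Phi(\cG)=\on{Cone}(\RG(\A^1,\cG)\to\cG_1)$. This functor is continuous, has finite amplitude, and kills constant complexes.

Suppose $\cG$ is constructible and equivariant for an action of $\Gm$ of positive weight. Then its cohomology sheaves are tame local systems on $\Gm$, and $\RG(\A^1,\cG)=\cG_0$. So $\Phi(\cG)$ is isomorphic to the vanishing cycles of $\cG$ at $0$, and it vanishes iff $\cG$ is constant.

Let $A$ be an affine scheme of finite type with a $\Gm$-action and a fixed point $a$. Write $A_a\subset A$ for the closed subscheme of points $z$ with $\lim_{t\to 0}tz=a$. A function $g$ has \emph{weight} $m$ if $g(tz)=t^mg(z)$.

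\begin{Lm}\label{Lm_hyp}
Let $F$ be a $\Gm$-equivariant constructible complex on $A$, and $g$ a function of weight $m>0$. Assume that $g$ is locally acyclic for $F$ on a punctured neighbourhood of $a$. Then
$$
\Phi\bigl(g_!(F|_{A_a})\bigr)\iso\Phi_g(F)_a .
$$
\end{Lm}

\begin{proof}
After an equivariant closed embedding we may assume that $A$ is a vector space. Set $\cG=g_!(F|_{A_a})$. Write $j$ for both inclusions $\Gm\subset\A^1$ and $g^{-1}(\Gm)\subset A$.

Let $\cL$ be a tame local system on $\Gm$, and $F_{\cL}=j_*(j^*F\otimes g^*\cL)$. As $\cL$ is an iterated extension of Kummer sheaves, $F_\cL$ is an iterated extension of weakly equivariant complexes. Braden's theorem (\cite{Br}, Theorem~1) therefore applies. It identifies the $*$-restriction to the attracting locus, followed by the $!$-direct image to the fixed locus, with the $!$-restriction to the repelling locus, followed by the $*$-direct image. Since $g$ vanishes on the repelling locus, the latter is zero for $F_\cL$. Taking the fibre at $a$ gives
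$$
\RG_c(A_a,F_{\cL})=0 .
$$
By the contraction principle on $\A^1$, this complex is the $!$-fibre at $0$ of $g_!(F_{\cL}|_{A_a})$. Hence
$$
g_!(F_{\cL}|_{A_a})\iso j_*(j^*\cG\otimes\cL).
$$

Take $*$-fibres at $0$, and pass to the colimit over the finite-dimensional subrepresentations $\cL$ of the regular representation of the tame fundamental group of $\Gm$. This colimit computes tame nearby cycles on both sides. By adjunction, the isomorphism is compatible with the maps from $\cG_0$. So $\Phi(\cG)$ is the compactly supported cohomology of $A_a\cap g^{-1}(0)$ with coefficients in the tame part of $\Phi_g(F)$. Any point of $A_a-\{a\}$ can be moved by $\Gm$ into the given punctured neighbourhood. Thus $\Phi(\cG)$ is the tame part of $\Phi_g(F)_a$.

It remains to see that each cohomology group $R$ of $\Phi_g(F)_a$ is tame (cf.\ \cite{Ve}). By equivariance, the isomorphism class of the inertia representation $R$ is invariant under all dilations of $\A^1$. Pick a prime $N\neq p$ larger than $\dim R$ and than the Swan conductor of $R$. The $N$-th roots of unity permute the irreducible constituents of $R$, so they fix each one. Each constituent then descends along $t\mapsto t^N$. Its Swan conductor is therefore divisible by $N$, hence zero. Since wild inertia acts semisimply, $R$ is tame.
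\end{proof}

\ssec{Charts}

\sssec{}\label{Sect_chart}
A \emph{datum} is a triple $\sigma=(h,E_M,s)$, where $h$ is any cocharacter, $E_M\in\Bun_M$, and $0\ne s\in\rH^0(X,(\gg_{-2})_{E_M}\otimes\Omega)$. Let $E$ be the induced $G$-torsor, so that $(E,s)$ is a Higgs bundle.

Pick a quasi-compact open $\cU\subset\Bun_G$ containing $E$. Let $D$ be an effective divisor of large degree. Then $\rH^0(X,\gg_E(-D))=0$, and the torsors in $\cU$ equipped with an isomorphism with $E$ over $D$ form a smooth quasi-projective scheme (cf.\ \cite{Va}, Lemma~3.1). The group $\Gm$ acts on it through $h:\Gm\to\on{Aut}(E|_D)$. The projection to $\cU$ is invariant, so sheaves pulled back from $\cU$ are equivariant. We keep the same notation for these pull-backs.

The tautological point $w$ is fixed, because $h$ acts on $E$ itself. By Sumihiro's theorem it has a $\Gm$-stable affine neighbourhood $W$. We have
$$
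T_wW=\oplus_i H_i,\qquad H_i=\rH^1(X,(\gg_i)_{E_M}(-D)),
$$
and $H_i$ has weight $i$.

\sssec{} Let $Z$ classify $U_{E_M}$-torsors on $X$ trivialized over $D$. The weight filtration of $U$ is central, so it presents $Z$ as a tower of torsors under $H_1,H_2,\ldots$. Each of them has a $\Gm$-equivariant section, since the bases are affine and $\Gm$ is linearly reductive. Choosing such sections, we get $Z\iso\oplus_{i>0}H_i$.

Extension of the structure group maps $Z$ equivariantly to $W_w$. Both schemes are smooth and contracted to a point, and the map is bijective on tangent spaces at that point. So $Z\iso W_w$.

Let $b: Z\to H_1$ be the projection. Let $\ev: Z\to\A^1$ be the pairing of the $H_2$-component with $s$. Extend $b$ and $\ev$ to maps on $W$ of weights $1$ and $2$. By homogeneity, $d(\ev)_w$ is the covector $\xi\in T^*_wW$ defined by $(E,s)$.

\begin{Def}
An object $K\in Shv(\cU)$ is \emph{$\sigma$-constant} if the complex $(b,\ev)_!(K|_Z)$ on $H_1\times\A^1$ is a pull-back from $H_1$.
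\end{Def}

\sssec{}\label{Sect_compare}
Suppose that $h=h_{\OO}$ and that $s$ is generically in $\gg^0_{-2}$. The chosen section gives a family of $P/V'$-torsors $\cF_c$ indexed by $c\in H_1$. The map $b^{-1}(c)\to\cX_{\cF_c}$ is a torsor under a connected unipotent group, and $\ev_s$ pulls back to $\ev$. This holds in families over $H_1$. So any $K\in\cF_{\OO}$ is $\sigma$-constant.

Conversely, any $\cF$ over $E_M$ agrees modulo $V$ with some $\cF_c$, and the two functions $\ev_s$ differ by a constant. So, if $K$ is $\sigma$-constant, its Fourier coefficient vanishes at all points over $(E_M,s)$.

\begin{Pp}\label{Pp_van}
If $K\in Shv(\cU)$ is constructible and $(E,s)\notin\SiSu(K)$, then $K$ is $\sigma$-constant.
\end{Pp}

\begin{proof}
Let $A=W\times H_1^*\times H_1$, where $\Gm$ acts with weight $1$ on each of the last two factors. Let $a=(w,0,0)$, and let $F$ be the pull-back of $K$. Set
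$$
g(z,\eta,c)=\ev(z)+\langle\eta,b(z)-c\rangle,\qquad \rho=(c,g): A\to H_1\times\A^1 .
$$
The map $\rho$ is equivariant. A covector $(\beta,\tau)$ pulls back at $a$ to $(\tau\xi,0,\beta)$, which can lie in $\SiSu(F)$ only if $\beta=0$ and $\tau=0$. By (S1), $\rho$ is ULA for $F$ near $a$.

We claim that $\cG=\rho_!(F|_{A_a})$ is constant. For a point $v\in H_1\times\A^1$, make the base change $\A^1\to H_1\times\A^1$, $t\mapsto t\cdot v$. Lemma~\ref{Lm_hyp}, applied to the function $t$ on the fibred product, shows that the pull-back of $\cG$ to $\A^1$ is constant. The map from the constant complex $\RG(\cG)$ to $\cG$ is an isomorphism at $0$ by the contraction principle. So it is an isomorphism at $v$, and the claim follows.

Now split $A_a=Z\times H_1^*\times H_1$ into the loci $b(z)=c$ and $b(z)\ne c$. The first one contributes $(b,\ev)_!(K|_Z)[-2\dim H_1]$ to $\cG$. On the second one, $(z,\eta,c)\mapsto(z,c,g)$ is an affine space bundle over $\{b(z)\ne c\}\times\A^1$. So its contribution is a pull-back from $H_1$. Such pull-backs are stable under cones, and we are done.
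\end{proof}

\sssec{Proof of Theorem~\ref{Th_main} i)} Restrict the Fourier coefficient to a scheme of finite type mapping to the stack of pairs $(\cF,s)$. This is a continuous functor of finite amplitude of $K|_{\cU}$, for a suitable quasi-compact $\cU$. By Section~\ref{Sect_ind} we may replace $K$ by a piece. The result is then constructible, and all its fibres vanish by Proposition~\ref{Pp_van} and Section~\ref{Sect_compare}. \QED

\ssec{The functors $\mu_J$}

\sssec{}\label{Sect_J}
Let $\sigma$ be any datum. Pick homogeneous functions $x_1,\ldots,x_N$ on $W$ which form a system of local parameters at $w$. Let $d_j$ be the weight of $x_j$. If $d_j\le 0$ then $x_j$ vanishes on $Z$. If $d_j=1$ then $x_j|_Z$ is a linear function of $b$.

Write covectors near $\xi$ as $d(\ev)+\sum_j\eta_jdx_j$. Then $(x_j,\eta_j)$ are Darboux coordinates centred at $\xi$. For $J\subset\{1,\ldots,N\}$ define near $\xi$ the Lagrangian
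$$
\Lambda_J=\{x_j=0\ \text{for}\ j\in J,\quad \eta_j=0\ \text{for}\ j\notin J\}.
$$
Let $Z_J\subset Z$ be given by $x_j=0$ for those $j\in J$ with $d_j=1$. Set
$$
\mu_J(K)=\Phi\bigl(\ev_!(K|_{Z_J})\bigr).
$$
This functor is continuous and has finite amplitude. It kills $\sigma$-constant objects, since $Z_J$ is the preimage under $b$ of a subspace of $H_1$.

\begin{Pp}\label{Pp_stalk}
There is an integer $r$ with the following property. Let $K$ be a constructible perverse sheaf on $\cU$ such that $\Lambda_J\cap\SiSu(K)\subset\{\xi\}$ near $\xi$. Then $\mu_J(K)$ is placed in degree $r$, and it is nonzero iff $\xi\in\SiSu(K)$.
\end{Pp}

\begin{proof}
Let $A=W\times\A^J$, where the coordinate $\eta_j$ has weight $2-d_j$. Let $a=(w,0)$, and let $F$ be the pull-back of $K$. It is perverse up to a shift independent of $K$. The function
$$
g=\ev+\sum_{j\in J}\eta_jx_j
$$
has weight $2$. The condition $dg\in\SiSu(F)$ says that $x_j=0$ for $j\in J$ and that $d(\ev)+\sum_{j\in J}\eta_jdx_j\in\SiSu(K)$. Near $a$ this locus is $\Lambda_J\cap\SiSu(K)$. So (S2) and Lemma~\ref{Lm_hyp} apply, and it suffices to compare $\mu_J(K)$ with $\Phi(g_!(F|_{A_a}))$.

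We have $A_a=Z\times\A^{J'}$ with $J'=\{j\in J\mid d_j\le 1\}$. On $A_a$ only the terms with $d_j=1$ remain in the sum defining $g$. As in Proposition~\ref{Pp_van}, the part of $A_a$ over $Z-Z_J$ contributes a constant complex. The part over $Z_J$ contributes $\ev_!(K|_{Z_J})[-2|J'|]$. Hence $\mu_J(K)[-2|J'|]\iso\Phi_g(F)_a$.
\end{proof}

\section{Extremal covectors}

In this section we prove Theorem~\ref{Th_main} ii). Fix $K\in Shv_{\Nilp}(\Bun_G)$ and a nonzero orbit $\OO$ which is maximal among the types in $\SiSu(K)$.

\ssec{The canonical reduction}

\sssec{} In this subsection $h=h_{\OO}$. Let $(E,\varphi)$ have type $\OO$. By (N1) and the properness of $G/P^-$, there is a unique reduction $E_{P^-}$ of $E$ for which $\varphi$ takes values in $\gg_{\le -2}$. Let $E_M$ be the induced $M$-torsor, and let $s$ be the image of $\varphi$ in $\gg_{-2}$. It lies generically in $\gg_{-2}^0$. Set
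$$
\delta(E,\varphi)=\deg(\gg/\gp^-)_{E_{P^-}}=\deg\gu_{E_M}.
$$

\begin{Lm}
The function $\delta$ is bounded above on Higgs bundles of type $\OO$.
\end{Lm}

\begin{proof}
There is a nonzero homogeneous $M$-equivariant polynomial map $\Delta:\gg_{-2}\to(\det\gu)^{-2}$. For $p=0$ take
$$
\Delta(f)=\prod_{i>0}\det\bigl(\on{ad}(f)^i:\gg_i\to\gg_{-i}\bigr).
$$
For $p>0$ use (N2): form this polynomial on the Chevalley lattice, divide it by its content, and reduce modulo $p$. Being equivariant, $\Delta$ has no zeros on $\gg_{-2}^0$. So $\Delta(s)$ is a nonzero section of $(\det\gu_{E_M})^{-2}\otimes\Omega^{\deg\Delta}$, and $2\delta\le\deg\Delta\cdot\deg\Omega$.
\end{proof}

\begin{Def}
A point of $\SiSu(K)$ of type $\OO$ is \emph{extremal} if it maximizes $\delta$ among such points.
\end{Def}

\begin{Lm}\label{Lm_split}
There is a datum $(h_{\OO},E_M,s)$, with $s$ generically in $\gg^0_{-2}$, whose Higgs bundle is extremal.
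\end{Lm}

\begin{proof}
Start with any extremal $(E,\varphi)$ and form $(E_M,s)$ as above. Conjugation by $h(t)^{-1}$ on $P^-$ extends to $t=0$. So does the operator $t^{-2}\Ad h(t)^{-1}$ on $\gg_{\le -2}$. We get a family of Higgs bundles over $\A^1$ with fibre $(E,t^{-2}\varphi)$ at $t\ne 0$ and $(E_M\times^MG,s)$ at $0$. The family lies over a quasi-compact open, and the singular support of a piece is closed and conical. So the fibre at $0$ is in $\SiSu(K)$. It has the same type and the same $\delta$.
\end{proof}

\begin{Lm}\label{Lm_iso}
Let $W\to\Bun_G$ be a smooth chart, and let $\xi\in T^*W$ lie over an extremal point. There is an isotropic subspace $\Theta\subset T_{\xi}(T^*W)$ with the following property. Let $\Lambda\subset T^*W$ be a smooth subvariety through $\xi$ with $T_\xi\Lambda\cap\Theta=0$. Then for every piece $K'$ of $K$ one has $\Lambda\cap\SiSu(K')\subset\{\xi\}$ near $\xi$.
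\end{Lm}

\begin{proof}
Let $\widetilde W$ classify a point of $W$, a reduction of the corresponding torsor to $P^-$, and a Higgs field with values in $\gg_{\le -2}$ which is generically in $\OO$. In families the last condition is imposed on each fibre. The natural map $\nu:\widetilde W\to T^*W$ is a monomorphism. Indeed, by (N1) the Higgs field determines the reduction on a fibrewise dense open set, and $G/P^-$ is separated. Let $\tilde\xi$ be the point over $\xi$, and let $\Theta$ be the image of the injective map $d\nu_{\tilde\xi}$.

Since $\gg_{\le -2}$ is orthogonal to $\gp^-$, the tautological covector on $\widetilde W$ pulls back to zero on $W\times_{\Bun_G}\Bun_{P^-}$. So $\nu^*$ kills the Liouville form, and hence its differential. Thus $\Theta$ is isotropic. This is the argument of \cite{Gi}.

Suppose the claim fails for $\Lambda$ and $K'$. Then there are a smooth connected curve $C$ and a nonconstant map $C\to\Lambda\cap\SiSu(K')$ sending a point $c_0$ to $\xi$. We get a nilpotent Higgs bundle $(E,\varphi)$ on $C\times X$. The closure of its generic orbit contains $\OO$, so this orbit is $\OO$ by maximality. Therefore $\varphi$ lies in $\OO$ on an open subset of $C\times X$ which meets $c_0\times X$. On this subset (N1) gives a reduction to $P^-$.

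Embed $G/P^-$ into $\PP(\cV)$ by its anticanonical bundle. As $C\times X$ is a smooth surface, the reduction extends to a map $\cL\to\cV_E$ from a line bundle, with finitely many zeros. For general $c$ we have $\deg\cL|_{c\times X}=-\delta(E_c,\varphi_c)$. Over $c_0$ the canonical reduction is given by the saturation of $\cL|_{c_0\times X}$. If $n_0$ is the number of zeros on $c_0\times X$, counted with multiplicities, we obtain
$$
\delta(E_c,\varphi_c)=\delta(E_{c_0},\varphi_{c_0})+n_0 .
$$
Since $\xi$ is extremal, $n_0=0$. So near $c_0$ the curve $C$ lifts to $\nu^{-1}(\Lambda)$, with $c_0$ going to $\tilde\xi$. But the tangent space of $\nu^{-1}(\Lambda)$ at $\tilde\xi$ is zero, a contradiction.
\end{proof}

\ssec{End of the proof of Theorem~\ref{Th_main}}

\begin{Pp}\label{Pp_nonvan}
Let $\sigma=(h,E_M,s)$ be a datum, with $h$ arbitrary, such that $(E,s)$ is extremal. Then $\mu_J(K)\ne 0$ for some $J$.
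\end{Pp}

\begin{proof}
Take $\Theta$ from Lemma~\ref{Lm_iso} for the chart of Section~\ref{Sect_chart}. We use Arnold's choice of a transversal coordinate Lagrangian. Let $R\subset T_wW$ be the projection of $\Theta$. Choose $J$ such that the $dx_j$, $j\in J$, restrict to a basis of $R^*$. A vector in $\Theta\cap T_{\xi}\Lambda_J$ projects to zero in $R$, so it is a vertical vector $\sum_{j\in J}\eta_jdx_j$. It annihilates $R$ because $\Theta$ is isotropic, so it is zero.

By Lemma~\ref{Lm_iso}, Proposition~\ref{Pp_stalk} applies to all pieces of $K$ over $\cU$ and to their subquotients. Hence $\rH^r\mu_J$ takes inclusions of pieces to injections. By continuity, each $\mu_J({}^p\rH^iK)$ is placed in degree $r$. It is nonzero for some $i$, since $\xi$ lies in the singular support of some piece. As $\mu_J$ has finite amplitude,
$$
\rH^{i+r}\mu_J(K)\iso\rH^r\mu_J({}^p\rH^iK)\ne 0. \qedhere
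$$
\end{proof}

\sssec{} Apply Proposition~\ref{Pp_nonvan} to the datum $\sigma$ of Lemma~\ref{Lm_split}. By Section~\ref{Sect_J}, $K$ is not $\sigma$-constant. By Section~\ref{Sect_compare}, $K\notin\cF_{\OO}$. \QED

\section{Special orbits}\label{Sect_special}

In this section $p=0$, and we prove Theorem~\ref{Th_special}. We modify a Higgs bundle of type $\OO$ at one point until it acquires a residue in $\OO$, and then use primitive ideals.

\ssec{Two lemmas}

\sssec{} Both lemmas concern constructible complexes on smooth varieties. By the Lefschetz principle we may prove them for $k=\CC$, in the classical topology and with complex coefficients.

\begin{Lm}\label{Lm_move}
Let $\pi: S'\to S$ be a $\PP^1$-fibration, $F$ a perverse sheaf on $S'$, and $0\neq\xi\in T^*_yS$. Assume that $\pi^*\xi\in\SiSu(F)$ at some point of $\pi^{-1}(y)$. Then $\pi^*\xi\in\SiSu(F\oplus\pi^*\pi_*F)$ at every point of $\pi^{-1}(y)$.
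\end{Lm}

\begin{proof}
We may assume that $\pi^*\xi\in\SiSu(F)$ at only finitely many points of the fibre. Pick $u$ with $u(y)=0$ and $du_y=\xi$. As $F$ is perverse, the support of $\Phi_{u\pi}(F)$ is the set of zeros of $u\pi$ at which $d(u\pi)\in\SiSu(F)$ (\cite{Ma}, Theorem~3.2). This set meets $\pi^{-1}(y)$ and is finite over a neighbourhood of $y$. So $y$ lies in the support of $\pi_*\Phi_{u\pi}(F)=\Phi_u(\pi_*F)$. Hence $\xi\in\SiSu(\pi_*F)$.
\end{proof}

\begin{Lm}\label{Lm_flag}
Let $\cB$ be the flag variety, $\mathsf m: T^*\cB\to\cN$ the moment map, and $S$ a smooth variety. If $F$ is constructible on $\cB\times S$ and $\SiSu(F)\subset\mathsf m^{-1}(Y)\times T^*S$, then $\SiSu(F)\subset\mathsf m^{-1}(Y^{sp})\times T^*S$.
\end{Lm}

\begin{proof}
The case of a point is known (cf.\ \cite{DF}), and we recall the argument. Assume $F$ irreducible and perverse. The global sections of the corresponding $\mathcal D$-module form a simple $\gg$-module with trivial central character. Its associated variety is $\Sigma=\mathsf m(\SiSu(F))$ by \cite{BB}. The associated variety of its annihilator is the closure of a special orbit $\OO_1$ by \cite{BB, BV}. So $\Sigma\subset\ov\OO_1$, and $2\dim\Sigma\ge\dim\OO_1$ by (\cite{Lo}, Theorem~1.1).

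Over each orbit, the symplectic form of $T^*\cB$ restricts to the pull-back of the Kirillov--Kostant form. So $\Sigma$ meets each orbit in an isotropic subvariety. By dimension, $\Sigma$ must meet $\OO_1$. Thus $\OO_1\subset Y$ and $\Sigma\subset Y^{sp}$.

Now let $S$ be arbitrary. The hypothesis is preserved by restriction to smooth locally closed subvarieties of $S$ (\cite{KS}, Corollary~6.4.4). In particular, the conclusion holds on each fibre $\cB\times y$. By generic smoothness, over a dense open subset of $S$ the fibres are non-characteristic for $F$. There the singular support of the restriction to a fibre is exactly the image of $\SiSu(F)$. So the conclusion holds over this open subset.

By noetherian induction, $S$ has a smooth stratification such that the conclusion holds for the restriction of $F$ over each stratum. Add the strata one at a time, using the triangles $j_!j^*F\to F\to i_*i^*F$. By (\cite{KS}, Propositions~5.4.4 and 6.3.2), the functors $i_*$ and $j_!$ preserve any condition $\SiSu\subset C\times T^*S$ with $C\subset T^*\cB$ closed and conical.
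\end{proof}

\ssec{Proof of Theorem~\ref{Th_special}}

\sssec{} Let $Y$ be the union of the closures of the types in $\SiSu(K)$. Let $(E,\varphi)\in\SiSu(K)$ have a maximal type $\OO\ne 0$. It suffices to show that $\OO\subset Y^{sp}$.

By Bala--Carter theory, $\OO$ contains an element $f$ which is distinguished in a standard Levi subalgebra, and has degree $2$ for its weighted Dynkin diagram there. The labels of this diagram are even. Halve them, and label the other simple roots by zero. This gives a cocharacter $\lambda$ of $G_{ad}$ with $\Ad(\lambda(t))f=tf$.

Pick $x\in X$ with $\varphi(x)\in\OO$, and a local parameter $t$ at $x$. Since the orbit map is smooth, $E$ has a trivialization on the formal disk in which
$$
\varphi=f\,dt=\Ad(\lambda(t))(f\,dt/t).
$$
The parahoric subgroup $\mathbf P=\Ad(\lambda(t))G[[t]]$ has reductive quotient $G$. With respect to it, $\varphi$ has a simple pole with residue $f$.

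\sssec{} Let $I\subset G[[t]]$ be an Iwahori subgroup. Let $I'\subset\mathbf P$ be the Iwahori subgroup given by a Borel subalgebra containing $f$. Under the residue pairing, $\varphi$ annihilates both $\Lie I$ and $\Lie I'$.

As in \cite{KL}, take a minimal gallery $I=I_0,\ldots,I_m=I'$. An affine root which is positive on one of its alcoves is positive on one of the two end alcoves. So $\Lie I_i\subset\Lie I+\Lie I'$, and $\varphi$ annihilates every $\Lie I_i$.

Let $\Bun_I$ be the stack of torsors with Iwahori level at $x$. Its covectors are the Higgs fields on $X-x$ which annihilate the Iwahori Lie algebra. Modifying $E$ along the gallery gives points $z_0,\ldots,z_m\in\Bun_I$. The points $z_{i-1}$ and $z_i$ lie in one fibre of the $\PP^1$-fibration $\pi_i$ attached to a minimal parahoric. The Lie algebra of this parahoric is $\Lie I_{i-1}+\Lie I_i$. So at both points $\varphi$ is the pull-back of the same covector on the base of $\pi_i$.

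\sssec{} Let $\pi$ be the $\cB$-fibration on $\Bun_I$ attached to the type of $\mathbf P$. Pick a quasi-compact open $\cU_m\ni z_m$ which is a union of fibres of $\pi$. Set $\cU_{i-1}=\pi_i^{-1}\pi_i(\cU_i)$.

Pulling back a suitable piece of $K$ and shifting, we get a perverse sheaf $K_0$ on $\cU_0$ with $(z_0,\varphi)\in\SiSu(K_0)$. Define
$$
K_i=\Bigl(K_{i-1}\oplus\bigoplus_j{}^p\rH^j(\pi_i^*\pi_{i*}K_{i-1})\Bigr)\Big|_{\cU_i}.
$$
By Lemma~\ref{Lm_move} and induction, $(z_i,\varphi)\in\SiSu(K_i)$. By the estimates for smooth pull-back and proper direct image, all Higgs fields in $\SiSu(K_i)$ take values in $Y$ on $X-x$.

Locally in the smooth topology of its base, $\pi$ is a projection $\cB\times S\to S$. The moment map sends the $\cB$-component of a covector to its residue with respect to the parahoric. As $Y$ is a closed $G_{ad}$-invariant cone, all residues in $\SiSu(K_m)$ lie in $Y$. By Lemma~\ref{Lm_flag} they lie in $Y^{sp}$. The residue of $(z_m,\varphi)$ is $f$, so $\OO\subset Y^{sp}$. The equality of categories follows from Theorem~\ref{Th_main}. \QED

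\section{Eisenstein series}

\ssec{} In this section we prove Theorem~\ref{Th_Eis}. Its second claim follows from the first one and Theorem~\ref{Th_main}.

\sssec{} Both functors are direct sums over the connected components of $\Bun_L$. Fix a component, so that $\tilde\gp$ is proper. By Section~\ref{Sect_ind} we may assume that $K\in Shv_{Y_L}(\Bun_L)$ is constructible.

Let $W\to\Bun_G$ be a smooth chart. Let $u$ be a function near $w\in W$ such that $du_w$ is a Higgs field $\varphi$ not taking values in $Y$. Set $\cZ=W\times_{\Bun_G}\Bunt_Q$, and let $z\in\cZ$ lie over $w$. By (S1) and properness, it suffices to show that $u\tilde\gp$ is locally acyclic for $\tilde\gq^*K\otimes\cI$ near $z$.

\sssec{} Let $E_L=\tilde\gq(z)$. Pick distinct points $y_1,\ldots,y_m\in X$ at which $z$ is a genuine $Q$-torsor, such that
$$
\varphi(y_1)\notin Y,\qquad \rH^1\bigl(X,\gl_{E_L}(y_1+\cdots+y_m)\bigr)=0 .
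$$
Let $t_i$ be a local parameter at $y_i$. Trivialize the universal $Q$-torsor on an \'etale neighbourhood of $(z,y_i)$ in $\cZ\times X$.

Let $\alpha$ run over the roots of $Q$, with root subgroups $x_\alpha$. Let $\nu$ run over a basis of the cocharacters of the maximal torus. Let $S$ be the affine space with coordinates $s_{i,\alpha},s_{i,\nu}$, and set
$$
\gamma_i=\prod_{\alpha}x_{\alpha}(s_{i,\alpha}/t_i)\prod_{\nu}\nu(1+s_{i,\nu}/t_i).
$$
Near $(0,y_i)\in S\times X$ this is a map to $Q$ defined off the divisor $t_i\prod_\nu(t_i+s_{i,\nu})=0$. It equals $1$ over $0\in S$. Its derivatives along $S$ span $t_i^{-1}\gq$.

Let $\cT$ be a small \'etale neighbourhood of $(0,z)$ in $S\times\cZ$, and write $\on{pr}:\cT\to\cZ$ for the projection. The branch of the above divisor through $y_i$ is finite over $\cT$ and lifts to the trivializing neighbourhood. Reglue the $Q$-torsor along these branches by the $\gamma_i$. This modifies the $G$-torsor and the $L$-torsor compatibly, and changes nothing near the defect. We get a map $\cT\to\Bunt_Q$.

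After refining $\cT$, this map lifts to $a:\cT\to\cZ$ with $a=\on{pr}$ over $0\in S$. By the fibrewise criterion, the resulting map $\cT\to S\times\cZ$ is \'etale near our point. So we may assume $a$ smooth. The preimages of $\Bun_Q$ under $a$ and $\on{pr}$ coincide. Hence $a^*\cI\iso\on{pr}^*\cI$ for both choices of $\cI$.

\sssec{} Set $v=u\tilde\gp a$ and $F=(\tilde\gq a)^*K$. We claim that
$$
(v,\on{pr}):\cT\to\A^1\times\cZ
$$
is ULA for $F$ near $(0,z)$. Locally, embed $\cZ$ into a smooth scheme $\cZ'$. Since $\A^1\times\Bun_L$ is smooth, $(v,\tilde\gq a)$ extends to an \'etale neighbourhood of $(0,z)$ in $S\times\cZ'$. By base change it suffices to check the condition of (S1) there.

The differential of $\tilde\gq a$ on $T_0S=\oplus_i\, t_i^{-1}\gq$ is the projection to $\oplus_i\, t_i^{-1}\gl$, followed by the coboundary map to $\rH^1(X,\gl_{E_L})$. It is surjective by the choice of the $y_i$. So the extended map to $\Bun_L$ is smooth at our point, and $\SiSu(F)$ is the pull-back of $\SiSu(K)$.

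Suppose that $\tau\,dv+\beta$, with $\beta\in T_z^*\cZ'$, is the pull-back of $\varphi'\in\SiSu(K)$. Restricting to $T_0S$, we find that
$$
\tau\varphi(y_i)=\varphi'(y_i)\quad\text{in}\ \gq^*=\gg/\gn,\ \text{for all}\ i.
$$
If $\tau\ne 0$, then $\varphi(y_1)\in Y_L+\gn\subset Y$, which is false. So $\tau=0$, and $\varphi'$ vanishes at all the $y_i$. By Serre duality $\varphi'=0$, and then $\beta=0$. The claim is proved.

\sssec{} The complex $e\boxtimes\cI$ on $\A^1\times\cZ$ is ULA over $\A^1$. By the composition property of ULA sheaves, $v$ is ULA for $F\otimes\on{pr}^*\cI\iso a^*(\tilde\gq^*K\otimes\cI)$. Since $a$ is smooth, we are done. \QED

\section{Case of $\GL_n$}

In this section we prove Theorem~\ref{Th_GL} and Corollary~\ref{Cor_GL}. For empty $Y$ the theorem is the equivalence $\LL_G$, so assume $0\in Y$. For a standard parabolic $Q$ with Levi $L$, let $\OO_L\subset\gg$ be the orbit of a regular nilpotent element of $\gl$. Then $d(\OO_L)$ is the Richardson orbit of $\check Q$. Call $Q$ \emph{relevant} if $\OO_L\not\subset Y$.

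\ssec{Constant terms}

\sssec{} Let $\CT_*: Shv(\Bun_G)\to Shv(\Bun_L)$ be the right adjoint of $\Eis_!$. We need the following fact (cf.\ \cite{FH}), and give a proof valid for any $p$.

\begin{Lm}\label{Lm_CT}
The functor $\CT_*$ preserves nilpotence of the singular support.
\end{Lm}

\begin{proof}
By Section~\ref{Sect_ind} we may assume $K$ constructible. Form a chart $W$ as in Section~\ref{Sect_chart}, for a cocharacter $h$ with $P=Q$. Near $w$ the fixed locus $W^0$ is a chart of $\Bun_L$, on which $\CT_*K$ is a shift of the hyperbolic localization of $K$ (see \cite{DG}).

A function $u$ on $W^0$ extends to an invariant function $\tilde u$ on $W$. Suppose that at some point $du$ is a non-nilpotent Higgs field for $L$. Then $d\tilde u$ is the induced Higgs field for $G$. So $\tilde u$ is locally acyclic for $K$ on an invariant neighbourhood of this point. Hyperbolic localization commutes with base change and nearby cycles (\cite{Ri}, Section~3). So $u$ is locally acyclic for $\CT_*K$ there, and we conclude by (S1).
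\end{proof}

\sssec{} Let $T$ be the diagonal torus. Consider data $\sigma=(2\check\rho,E_T,s)$, so that $s$ has one component for each simple root. Here $H_1=0$, and $\mu_J$ does not depend on $J$. Let $\mu^!_\sigma(K)$ be defined like $\mu_J(K)$, with $!$-restriction to $Z$ and $\ev_*$ in place of $*$-restriction and $\ev_!$.

This functor is continuous and has finite amplitude. For constructible $K$ it is dual, up to a fixed shift, to $\mu_J$ of the Verdier dual of $K$. Verdier duality preserves perversity and singular support. So Proposition~\ref{Pp_van}, Section~\ref{Sect_ind} and the proof of Proposition~\ref{Pp_nonvan} give, for $K\in Shv_{\Nilp}(\Bun_G)$,
\begin{equation}\label{eq_dual}
\begin{aligned}
\mu^!_\sigma(K)&=0 &&\text{if}\ (E,s)\notin\SiSu(K),\\
\mu^!_\sigma(K)&\ne 0 &&\text{if}\ (E,s)\ \text{is extremal}.
\end{aligned}
\end{equation}

Suppose that the nonzero components of $s$ are exactly those at the simple roots of $L$. Then $(E,s)$ has type $\OO_L$. The analog of $\mu^!_\sigma$ for $L$ is a Whittaker coefficient on $\Bun_L$, and all Whittaker coefficients arise in this way. By base change, its value on $\CT_*K$ is $\mu^!_\sigma(K)$ up to a shift. Call an object of $Shv_{\Nilp}(\Bun_L)$ \emph{degenerate} if all its Whittaker coefficients vanish.

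\begin{Pp}\label{Pp_aut}
An object $K\in Shv_{\Nilp}(\Bun_G)$ lies in $Shv_Y(\Bun_G)$ iff $\CT_*K$ is degenerate for every relevant $Q$.
\end{Pp}

\begin{proof}
The ``only if'' part follows from the first line of (\ref{eq_dual}). Conversely, let $\OO\not\subset Y$ be a maximal type in $\SiSu(K)$. Lemma~\ref{Lm_split} gives an extremal point consisting of a graded bundle $E=\oplus E_i$ and maps $s: E_i\to E_{i-2}\otimes\Omega$.

Decompose its generic fibre into graded Jordan blocks $C_1\oplus\cdots\oplus C_m$. Filter $E$ by the subbundles with generic fibres $C_1\oplus\cdots\oplus C_j$. They are graded and $s$-stable. The associated graded Higgs bundle is a specialization of $(E,s)$, so it lies in $\SiSu(K)$. Its generic fibre and the degrees of the $E_i$ are unchanged, so it is again extremal.

It is a sum of line bundles, and within each block $s$ maps each line bundle nontrivially to the next one. So it comes from a datum $(2\check\rho,E_T,s)$ attached to a Levi $L$ with $\OO_L=\OO$. By the second line of (\ref{eq_dual}), the corresponding $\CT_*K$ is not degenerate.
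\end{proof}

\ssec{Spectral Eisenstein series}

\sssec{} Let $\Eis^{spec}$ be the pull-push functor on ind-coherent sheaves along
$$
\LS_{\check L}\gets\LS_{\check Q}\to\LS_{\check G}.
$$
Recall that $\IndCoh_0(\LS_{\check L})\iso\QCoh(\LS_{\check L})$. The following lemma is a variant of the generation theorem of (\cite{AG}, Section~13), with the same method of proof.

\begin{Lm}\label{Lm_spec}
The category $\IndCoh_{Y^{\vee}}(\LS_{\check G})$ is generated under colimits by the images of $\IndCoh_0(\LS_{\check L})$ under $\Eis^{spec}$, for relevant $Q$.
\end{Lm}

\begin{proof}
Local systems trivialized at a point $x\in X$ form a disjoint union of formal affine schemes (\cite{AGKRRV}, Theorem~1.4.5). So $\QCoh(\LS_{\check Q})$ is generated by the tautological bundles at $x$ attached to irreducible representations of $\check Q$. These come from $\check L$. It remains to find the category generated by the direct images of $\IndCoh_0(\LS_{\check Q})$.

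We use the following result of (\cite{AG}, Section~8.4). Let $f$ be a proper schematic map of quasi-smooth stacks. Then $f_*(\IndCoh_0)$ generates $\IndCoh_\Sigma$, where $\Sigma$ is the projection of the kernel of the singular codifferential of $f$.

Our stacks are formal, and we reduce to this result as follows. By (\cite{AGKRRV}, Theorem~5.4.2), a connected component $\cZ$ of $\LS_{\check G}$ carries finitely many topologically nilpotent functions whose derived zero locus $i:\cZ_0\to\cZ$ is algebraic. It is quasi-smooth, and $\on{Sing}(\cZ)$ is closed in $\on{Sing}(\cZ_0)$. For a closed conical $\Sigma\subset\on{Sing}(\cZ)$, both $i_*$ and $i^!$ preserve the condition of having singular support in $\Sigma$. This is seen on $!$-fibres, using that $i^!i_*F$ is a finite extension of shifts of $F$. Every object on $\cZ$ lies in the subcategory generated by its Koszul complex. So $i_*\IndCoh_\Sigma(\cZ_0)$ generates $\IndCoh_\Sigma(\cZ)$. The same holds on the preimage of $\cZ$ in $\LS_{\check Q}$, and base change to $\cZ_0$ does not change the kernel of the singular codifferential.

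Take for $f$ the disjoint union of the maps $\LS_{\check Q}\to\LS_{\check G}$ over relevant $Q$. Then $\Sigma$ consists of the local systems with a horizontal endomorphism $A$ lying in the nilradical of a reduction to some relevant $\check Q$. Such an $A$ lies in $\ov{d(\OO_L)}\subset Y^\vee$. Conversely, let $A$ lie in $d(\OO)$ with $\OO\not\subset Y$. The subsystems $\ker A^i$ form a flag, whose successive ranks are the parts of the partition of $\OO$. This is a reduction to a relevant $\check Q$, and $A$ lies in its nilradical. So $\Sigma$ is the locus defined by $Y^{\vee}$.
\end{proof}

\ssec{End of the proof of Theorem~\ref{Th_GL}}

\sssec{} We use three properties of the Langlands functor.
\begin{itemize}
\item[a)] The functor $\LL_L$ is an equivalence. Indeed, by (\cite{GR}, Theorem~1.3.9) it is an equivalence onto the category attached to a union of components. As $L$ is a product of general linear groups, exterior products show that all components occur.
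\item[b)] The functors $\LL_L,\LL_G$ intertwine $\Eis_!$ and $\Eis^{spec}$, up to shifts and a translation of $\Bun_L$ by a torsor under the center (\cite{GR}, Section~1.4).
\item[c)] The object $\LL_L(K')$ is right orthogonal to $\IndCoh_0(\LS_{\check L})$ iff $K'$ is degenerate.
\end{itemize}

To see c), recall from (\cite{GR}, Sections~1.1--1.3) that the projection of $\LL_L$ to $\QCoh(\LS_{\check L})$ is Hecke linear, and that its composition with $\Gamma_!$ is the vacuum Whittaker coefficient. The twists of $\Gamma_!$ by tautological bundles form a conservative family. So the orthogonality means that the vacuum coefficient kills all Hecke transforms of $K'$. By the geometric Casselman--Shalika formula \cite{FGV}, irreducible Hecke transforms give the Whittaker coefficients attached to divisors with values in dominant coweights. Since the center of $L$ is a torus, these are all the Whittaker coefficients.

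The normalizations in b) do not matter here. Degeneracy is invariant under central translations, and the set of relevant conjugacy classes is stable under passing to opposite parabolics.

\sssec{} Let $K\in Shv_{\Nilp}(\Bun_G)$. By Lemmas~\ref{Lm_CT} and \ref{Lm_spec} and properties a)--c), $\LL_G(K)$ is right orthogonal to $\IndCoh_{Y^\vee}(\LS_{\check G})$ iff $\CT_*K$ is degenerate for all relevant $Q$. By Proposition~\ref{Pp_aut} and Theorem~\ref{Th_main}, this means that $K\in F_{\Nilp,Y}$.

The right adjoint to the inclusion of $\IndCoh_{Y^\vee}$ identifies this category with the quotient by its right orthogonal. It commutes with Hecke functors, which act by tensoring with dualizable objects. \QED

\sssec{Proof of Corollary~\ref{Cor_GL}} For the indicated $Y$ we have $Y^\vee=\ov{d(\OO)}$. For uniqueness, it suffices to find for each orbit $\OO'$ an object of $Shv_{\ov{\OO'}}(\Bun_G)$ whose singular support has a point of type $\OO'$.

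Let $\OO'$ be the Richardson orbit of $Q$. Take an $L$-torsor $E_L$ each of whose blocks is a sum of copies of one line bundle, the degrees of these line bundles decreasing rapidly. Let $E$ be the induced bundle. Apply $\Eis_!$ to the constant sheaf on the component of $E_L$. The result lies in $Shv_{\ov{\OO'}}(\Bun_G)$ by Theorem~\ref{Th_Eis}. Near $E$ it is the constant sheaf on the Harder--Narasimhan stratum, whose conormal space at $E$ is $\rH^0(X,\gn_{E_L}\otimes\Omega)$. The bundle $\gn_{E_L}\otimes\Omega$ is globally generated, so it has a section of type $\OO'$. \QED

\end{document}
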